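\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\p}{\mathbb P}\newcommand{\E}{\mathbb E}\newcommand{\eps}{\varepsilon}
\newcommand{\cN}{\mathcal N}\newcommand{\cE}{\mathcal E}\newcommand{\tH}{\widetilde H}
\DeclareMathOperator{\ind}{ind}\DeclareMathOperator{\dist}{dist}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Smoothness of the density of states]{Smoothness of the density of states throughout the localized regime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Anderson model on $\Z^d$, $d\ge3$, with an arbitrary bounded non-constant single-site law, for instance a finitely supported one. We prove that the integrated density of states is $C^\infty$ on every interval of localization. If the atoms of the law are small enough and the coupling is large, it is $C^\infty$ on the whole line.
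\end{abstract}

\maketitle

\section{Introduction}

\subsection{Outline of the main results}

Independent random choices tend to produce regular measures even when each choice is discrete. For random maps with no common invariant measure, stationary measures are H\"older under a power moment (Gorodetski, Kleptsyn and Monakov \cite{GKM}) and log-H\"older under a logarithmic moment (Monakov \cite{Mo}). The second paper draws a parallel with spectral theory. Let
\[
(Hu)(x)=\sum_{y\sim x}u(y)+V_xu(x),\qquad x\in\Z^d,
\]
where the $V_x$ are bounded and i.i.d., and let $\cN(E)=\E\langle\delta_0,1_{(-\infty,E]}(H)\delta_0\rangle$ be the integrated density of states.

\begin{theorem}[Craig, Simon, \cite{CS}]
For $0<\eps<1/2$ one has $\cN(E+\eps)-\cN(E)\le C/|\log\eps|$.
\end{theorem}

This bound makes no use of independence. For $d=1$ independence enters through products of random matrices and their stationary measures, and $\cN$ is H\"older \cite{L}. In general it is no better: for a Bernoulli potential at large coupling the measure $d\cN$ is singular \cite{ST,CKM,MM}. Two questions suggest themselves.
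\begin{itemize}
\item How much regularity does independence alone create in higher dimension, where there is no finite-dimensional random dynamical system?
\item Does the singularity caused by strong discrete disorder persist there?
\end{itemize}
We answer them for $d\ge3$ in the localized regime. Precise statements are in Section~\ref{s:results}.

\begin{theorem}
Let $d\ge3$. For every bounded non-constant single-site law, $\cN$ is $C^\infty$ on every interval of localization.
\end{theorem}

\begin{theorem}
Let $d\ge3$. If all atoms of the single-site law have mass at most $p_d$, a positive constant depending only on $d$, then at large coupling $\cN\in C^\infty(\R)$.
\end{theorem}

\subsection{Earlier work and applications}

If the single-site law has a bounded density, then $\cN$ is Lipschitz \cite{W}. For smooth densities, smoothness of $\cN$ was proved at large disorder in \cite{BCKP} and in the localized regime by Dolai, Krishna and Mallick \cite{DKM}. These proofs transfer regularity from the law to $\cN$.

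For discrete laws, localization near the spectral edge is due to Bourgain and Kenig \cite{BK} in the continuum, and to Ding and Smart \cite{DS}, Li and Zhang \cite{LZ}, and Li, Liu and Zhang \cite{LLZ} on the lattice. The Wegner estimates in these works have logarithmic strength. The closest result on $\cN$ is that of Imbrie \cite{I}. For the uniform law on $n$ equally spaced points at large coupling, he proved log-H\"older continuity with an exponent that is large when $n$ is large. For $d\ge3$ our second theorem replaces this by $C^\infty$. We also obtain the linear Wegner estimate for every law in the localized regime. For $d=1$, Bourgain \cite{B} proved finite smoothness for certain small algebraic Bernoulli couplings.

The source of smoothness is that a localized wave has a given small amplitude at many sites. Chulaevsky \cite{Ch} exploited a similar abundance of comparable contributions in models whose potential is itself an infinite linear combination of Bernoulli variables. Here the dependence is nonlinear, and the existence of those sites is the main difficulty. We use multiscale analysis \cite{FS,DK}, free sites \cite{BK}, a Bernoulli decomposition in the spirit of \cite{AGKW}, and the cone property \cite{LZ}. Adaptive revealing of the potential is also central in \cite{I,LLZ}. Our method gives nothing for $d=2$ or outside the localized regime.

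Section~\ref{s:results} states the results. Section~\ref{s:msa} contains the multiscale estimates, Section~\ref{s:smooth} proves smoothness, and Section~\ref{s:examples} treats large disorder and spectral edges. Three deterministic lemmata are proved in Appendix~\ref{app}.

\section{Main results}\label{s:results}

Throughout, $d\ge3$, the law of $V_0$ is not a point mass, $|V_0|\le M$, and $|E|\le M+2d+1$. Put $A=4M+10d$. We write $|x|$ for the sup norm of a site, and $\Lambda_r(X)$ for the set of sites within distance $r$ of a site or a set $X$.

\begin{definition}
A site $x$ is \emph{$(r,\gamma,\tau)$-good} at energy $E$ if every function $u$ satisfies
\begin{equation}\label{e:good}
|u(x)|\le A^{-\gamma r}\max_{\Lambda_r(x)}|u|+A^{r^\tau}\max_{\Lambda_r(x)}|(H-E)u| .
\end{equation}
An open interval $I$ is an \emph{interval of localization} if there are $\gamma>0$ and $\tau<1$ such that, for every $\kappa$,
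\[
\sup_{E\in I}\p\big(0\text{ is not $(r,\gamma,\tau)$-good at }E\big)=O(r^{-\kappa}),\qquad r\to\infty .
\]
\end{definition}

This is the usual conclusion of a fixed-energy multiscale analysis. Indeed, \eqref{e:good} holds if the Dirichlet Green function of $\Lambda_{r-1}(x)$ has a stretched exponential norm bound and is exponentially small between $x$ and the boundary.

\begin{theorem}\label{t:main}
The function $\cN$ is $C^\infty$ on every interval of localization.
\end{theorem}

\begin{corollary}\label{c:wegner}
Let $I'$ be a compact subset of an interval of localization. There are $C,c>0$ such that the operator $H_L$ on the torus $(\Z/L\Z)^d$ satisfies
\[
\E\operatorname{Tr}1_{[E-\eps,E+\eps]}(H_L)\le C\eps L^d\qquad\text{for all }E\in I',\ \eps\ge e^{-cL^{1/4}}.
\]
\end{corollary}

\begin{theorem}\label{t:large}
There is $p_d>0$ with the following property. Let $V_x=g\omega_x$, where the law of $\omega_0$ is bounded and has no atom of mass greater than $p_d$. Then $\cN\in C^\infty(\R)$ for all large $g$.
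\end{theorem}

The hypothesis of Theorem~\ref{t:main} is never empty.

\begin{proposition}\label{p:edge}
The top and the bottom of the almost sure spectrum lie in intervals of localization.
\end{proposition}

\section{Multiscale estimates}\label{s:msa}

\subsection{Outline of the proof}

We study the Green function at distance $\eps=A^{-D}$ from the real axis, and all errors must be $e^{-D^{1+c}}$ for some $c>0$.
\begin{enumerate}
\item We reveal the potential near resonant boxes. The remaining \emph{free} sites stay independent, and a perturbation of rank $q$ removes all deep resonances (Sections~\ref{ss:scales} and \ref{ss:free}).
\item A monotone eigenvalue count shows that $q$ resonances of depth $\rho$ cost almost $e^{-q\rho}$. Hence $q$ is a small power of $D$ (Sections~\ref{ss:wegner} and \ref{ss:crit}).
\item The rough part of the Green function is a superposition, of total mass $e^{CqD}$, of oscillating terms. In each term a free site $x$ shifts the phase by about $|u(x)|^2$, where $u$ is a very large approximate solution.
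\item We show that $|u|$ is of order one at $N\gg qD$ free sites (Section~\ref{ss:gentle}). Averaging over them gains $e^{-cN}$ (Section~\ref{ss:osc}).
\end{enumerate}

\subsection{Scales and regular sites}\label{ss:scales}

Fix $\lambda_0,p_0\in(0,1]$ with $\p(|V_0-v|\ge\lambda_0)\ge2p_0$ for all $v$. Given $V_x$, draw $V'_x$ from the single-site law conditioned on $|V_x'-V_x|\ge\lambda_0$. Given the unordered pair $\{V_x,V_x'\}$, each member equals $V_x$ with probability at least $p_0$. So we can write
\[
V_x=v_x+\lambda_x\sigma_x,\qquad \lambda_0\le\lambda_x\le A,\qquad\sigma_x\in\{0,1\},
\]
where, given all pairs, the $\sigma_x$ are independent and take each value with probability at least $p_0$. To \emph{flip} $x$ is to change $\sigma_x$.

We use two elementary facts repeatedly.

\emph{Cone property.} Let $e$ be a unit lattice vector and suppose that $|(H-E)u(x+e)|\le|u(x)|/2$. Then $|u|\ge|u(x)|/A$ at one of the sites $x+e$, $x+2e$, $x+e+e'$, where $e'\perp e$ is a unit lattice vector. Iterating gives an \emph{$e$-path}.

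\emph{Covering bound.} Attach events of probability at most $p$ to $v$ sites, and suppose that they are independent for sites mutually more than $\varrho$ apart. Outside probability $(vp)^n$, the sites where they occur are covered by $n$ boxes of radius $\varrho$.

Let $\chi\in(0,1)$ be the absolute constant of Lemma~\ref{l:tree}. Fix $\gamma>0$ and $0<\alpha\le\chi^2/400$, and put
\[
\tau=1-2\alpha,\quad\zeta=1-3\alpha,\quad r_{i+1}=r_i^{1+\alpha},\quad J_i=\lceil4(r_{i+1}/r_i)^\zeta\rceil,
\]
\[
\gamma_0=2\gamma,\qquad\gamma_{i+1}=\gamma_i(1-100J_ir_i/r_{i+1}).
\]
Fix $i_0$ with $(1+\alpha)^{i_0}\ge2000d^2$, then a large $\kappa=\kappa(d,\alpha)$, and then a large integer $r_0$. In particular $\gamma_i\ge\gamma$. Note that $r_{i+1}^\tau\le r_i^{1-\alpha}$. \emph{In this section no constant or threshold depends on $A$ or $E$.}

Call a site \emph{$i$-good} if it is $(r_i,\gamma_i,\tau)$-good. Iterating \eqref{e:good} shows that
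\begin{equation}\label{e:her}
\text{if all sites of $\Lambda_{r_{i+1}}(x)$ are $i$-good, then $x$ is $(i+1)$-good.}
\end{equation}
For $i\ge1$ let $B_i$ be the set of sites that are not $i$-good. Let $B_0$ be the set of sites that fail to be $0$-good either for $V$ or after some single flip. Once a top index $j$ is fixed, a site is \emph{regular} if it lies outside
\[
R=\bigcup_{i\le j}\Lambda_{10r_{i+1}}(B_i).
\]
To find regular sites, put $Z_{i_0}=\Lambda_{20r_{i_0}}(\bigcup_{i<i_0}B_i)$. Let $Z_{i+1}$ consist of $\Lambda_{20r_{i+1}}(B_i)$ and of all $z$ such that $Z_i\cap\Lambda_{2r_{i+1}}(z)$ cannot be covered by $J_i$ boxes of radius $100r_i$. The event $z\in Z_i$ depends only on $\Lambda_{30r_i}(z)$. Finally, put
\[
X_i=Z_i\cup\bigcup_{i\le i'\le j}\Lambda_{20r_{i'+1}}(B_{i'}),\qquad i_0\le i\le j.
\]

\begin{lemma}\label{l:path}
Let $\Gamma$ be connected by steps of length at most $2$, let $z\in\Gamma\setminus X_i$, and suppose that $\Gamma\not\subset\Lambda_{r_i}(z)$. Then $\Gamma\cap\Lambda_{2r_i}(z)$ contains $2^{i-i_0}$ points, called \emph{leaves}, whose $r_{i_0}$-neighbourhoods are disjoint and consist of regular sites. Given $z$, the set of leaves belongs to a deterministic family with at most $r_0^{C2^{i-i_0}}$ members, where $C=C(d,\alpha)$.
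\end{lemma}

\begin{proof}
If $i>i_0$, choose points of $\Gamma\cap\Lambda_{r_i}(z)$ at distances $1000mr_{i-1}+O(1)$ from $z$, for $m=1,\dots,J_{i-1}+2$. A box of radius $100r_{i-1}$ contains at most one of them, so two lie outside $Z_{i-1}$. Repeat from each of these two, down to level $i_0$. A leaf is within $2r_{i'}$ of its ancestor at level $i'$, and that ancestor is not in $Z_{i'}$. This gives regularity. There are at most $\prod_{i_0\le i'<i}(3r_{i'+1})^{d2^{i-i'}}$ choices, which gives the count because $1+\alpha<2$.
\end{proof}

An index $i_*\ge i_0$ will be chosen in Section~\ref{ss:crit}. Put $f_i=\frac\kappa2\log r_i$ for $i\le i_*$ and $f_i=f_{i_*}(r_i/r_{i_*})^\zeta$ for $i>i_*$. Then $f_i\ge\frac\kappa2\log r_i$ and $J_if_i\ge4f_{i+1}$ for all $i$. We aim at the bounds
\begin{equation}\label{e:P}
\p(0\in B_i)\le e^{-f_i}.
\end{equation}
If they hold for all indices less than $i$, then
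\begin{equation}\label{e:PZ}
\p(0\in Z_i)\le e^{-f_{i-1}/C_0},\qquad C_0=4(1+\alpha)^{i_0}.
\end{equation}
For $i=i_0$ this is a union bound. The induction step follows from the covering bound, which gives
\[
\p(0\in Z_{i+1})\le(41r_{i+1})^de^{-f_i}+\big((5r_{i+1})^de^{-f_{i-1}/C_0}\big)^{J_i}.
\]

\subsection{Free sites and the reference operator}\label{ss:free}

We work on a torus of side $T$. Here $r_j$ is large, and $T\ge r_j^3$ is at most a fixed power of $r_j$. Put $\eta=A^{-r_j^{1-\alpha}}$.

Let $S$ be a set of sites mutually more than $2r_0$ apart. Let $B_0(S)$ be the set of sites that fail to be $0$-good for some choice of $\sigma|_S$. Then $B_0(S)\subset B_0$. Define $R(S)\subset R$ by using $B_0(S)$ in place of $B_0$, and call the sites of $F=S\setminus R(S)$ \emph{free}. The \emph{data} consist of $S$, all pairs, the sets $B_0(S),B_1,\dots,B_j$, and the potential outside $F$.

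\begin{lemma}\label{l:free}
Flips in $F$ do not change the data. Hence, given the data, the $\sigma_x$ with $x\in F$ are independent and take each value with probability at least $p_0$.
\end{lemma}

\begin{proof}
The set $B_0(S)$ does not change. Suppose that the bad set of level $i<j$ does not change. If it meets $\Lambda_{r_{i+1}}(x)$, then this box contains no free site. Otherwise $x$ is $(i+1)$-good before and after the flips, by \eqref{e:her}.
\end{proof}

For $x\in F$, apply \eqref{e:good} successively at the scales $r_0,\dots,r_j$. For every $u$ this gives
\begin{equation}\label{e:reg}
|u(x)|\le2A^{r_0^\tau}\max_{\Lambda_{2r_j}(x)}|(H-E)u|+A^{-\gamma r_j}\|u\|_\infty .
\end{equation}
For $W\subset B_j$ and $\sigma\in\{0,1\}^F$ put
\[
\tH_\sigma=H_\sigma+1_W,\qquad G_\sigma=(\tH_\sigma-E)^{-1},\qquad K_\sigma=1-(G_\sigma)_{WW}.
\]
We extend vectors $\varphi\in\C^W$ by zero. Then
\begin{equation}\label{e:K}
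(H_\sigma-E)G_\sigma\varphi=K_\sigma\varphi,\qquad(G_\sigma\varphi)|_W=\varphi-K_\sigma\varphi .
\end{equation}

\begin{lemma}\label{l:green}
Suppose that $\|G_\sigma\|\le\eta^{-k}$ for one $\sigma$, where $k\in\{2,3\}$. Then $\|G_\sigma\|\le\eta^{-k-1}$ for all $\sigma$. Moreover, for all $\sigma$, $x\in F$ and $y$,
\begin{gather}
|G_\sigma(x,y)|\le3A^{r_0^\tau},\qquad|G_\sigma(x,y)|\le A^{-\sqrt{|x-y|}}+\eta\quad\text{if }|x-y|>r_0,\label{e:G}\\
A^{-r_0}\le|1+(-1)^{\sigma_x}\lambda_xG_\sigma(x,x)|\le A^{r_0}.\label{e:G2}
\end{gather}
\end{lemma}

\begin{proof}
Note that $\tH=H$ on $\Lambda_{2r_j}(F)$. If $\|\psi\|=1$ and $\|(\tH_{\sigma'}-E)\psi\|<\eta^{k+1}$, then $|\psi|\le A^{r_0}\eta^{k+1}$ on $F$ by \eqref{e:reg}. So $\|(\tH_\sigma-E)\psi\|<\eta^k$, a contradiction.

The first bound in \eqref{e:G} is \eqref{e:reg} for $u=G_\sigma(\cdot,y)$. If $|x-y|>r_0+\dots+r_i$, the source is absent from the first $i+1$ steps of the iteration. The bound then improves to $3A^{-\gamma r_i+r_{i+1}^\tau}$ for $i<j$, and to $A^{-\gamma r_j}\eta^{-4}$ for $i=j$. Finally, the expression in \eqref{e:G2} is the ratio of the determinants after and before a flip at $x$. Its reciprocal has the same form.
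\end{proof}

\begin{lemma}\label{l:W}
There is a set $W\subset B_j$, determined by the data, such that for every $\sigma$ we have $\|G_\sigma\|\le\eta^{-3}$, and $H_\sigma$ has at least $|W|$ eigenvalues within $\eta^{1/2}$ of $E$.
\end{lemma}

\begin{proof}
Take $\sigma=0$, and let $W$ maximize $\eta^{|W|}|\det(H_0+1_W-E)|$ over all subsets of the torus. The maximum is positive, since the determinant is a nonzero multi-affine polynomial in the diagonal entries. Compare $W$ with the sets that differ from it in one or two sites. This bounds the principal minors of orders one and two of the symmetric matrix $G_0+1-2\cdot1_W$. It follows that all its entries are at most $2/\eta$ in modulus, and that those of $K_0$ are at most $2\eta$. So $\|G_0\|\le\eta^{-2}$.

By \eqref{e:K}, for $w\in W$ the function $G_0\delta_w$ shows that $w$ is not $j$-good. Thus Lemma~\ref{l:green} applies. By \eqref{e:K} and \eqref{e:reg}, every $u=G_0\varphi$ satisfies $\|(H_\sigma-E)u\|\le\eta^{1/2}\|u\|$ for all $\sigma$.
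\end{proof}

We shall often take $S$ at random. Give the sites i.i.d.\ uniform labels, independent of everything else, and let $S_h$ be the set of sites $x$ whose label is the smallest in $\Lambda_h(x)$. Its points are more than $h$ apart, and $\p(x\in S_h)\ge(3h)^{-d}$.

\subsection{The cost of several resonances}\label{ss:wegner}

\begin{proposition}\label{p:wegner}
There is $\rho_*$, independent of $i_*$, with the following property. Let $\rho\ge\rho_*$, $1\le q\le\rho$ and $\rho^4\le T\le\rho^{10}$. Suppose that \eqref{e:P} holds whenever $r_i\le\rho^{\alpha}$. Then, on the torus of side $T$,
\[
\p\big(H\text{ has at least $q$ eigenvalues within $A^{-\rho}$ of }E\big)\le\exp(-q\rho^{1-\alpha/2}).
\]
\end{proposition}

\begin{proof}
Let $\ell=r_j$ be the largest scale not exceeding $\rho^{\alpha/20d}$. Put $\eps=A^{-\rho}$, $X=X_j$ and $n=\lceil q\rho\ell^{-3d-3}\rceil$. By \eqref{e:P}, \eqref{e:PZ} and the choice of $\kappa$, outside probability $2e^{-n}$ the set $X$ is covered by $2n$ boxes of radius $\ell^2$. In that case
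\begin{equation}\label{e:X}
|B_j|\le|X|\le Cq\rho\,\ell^{-d-3}.
\end{equation}
In Steps 1 and 2 we fix such a configuration, and a real space $\cE$ spanned by $q$ orthonormal eigenfunctions with eigenvalues within $\eps$ of $E$.

\emph{Step 1: many directions decay across slabs.} Cut the torus along a hyperplane $x_1=\text{const}$ and divide it into consecutive slabs $P_1,\dots,P_{t_*}$ of thickness between $\ell^2$ and $3\ell^2$. For some position of the cut, $\dist(P_{t_*},X)\ge\rho^2$. Take this position, and define quadratic forms on $\cE$ by
\[
Q_t(\psi)=\eps\|\psi\|^2+\sum_{t'\ge t}\|\psi1_{P_{t'}}\|^2 .
\]
Then $Q_1\ge\|\psi\|^2$. Iterating \eqref{e:good} for each eigenfunction gives $Q_{t_*}\le2\eps\|\psi\|^2$. The cone property in the direction $e_1$ gives $Q_t\le A^{C\ell^2}Q_{t+1}$. Let $d_t$ be the number of eigenvalues of $Q_t$ relative to $Q_{t+1}$ that exceed $1+1/T$. Comparing determinants, we get $\sum_td_t\ge cq\rho\ell^{-2}$.

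In the span of the corresponding eigenvectors, let $\cE_t$ consist of the functions that vanish on $X\cap(P_{t-1}\cup P_t)$. By \eqref{e:X}, $\sum_t\dim\cE_t\ge cq\rho\ell^{-2}$. We claim that for every nonzero $\psi\in\cE_t$ there is a regular $y\in P_{t-1}$ with
\begin{equation}\label{e:back}
\psi(y)^2\ge A^{2\ell}Q_t(\psi).
\end{equation}
Indeed, some $x\in P_t$ has $\psi(x)^2\ge Q_t(\psi)/2T^{d+1}$. This site is not in $X$, so it is $j$-good. Hence $|\psi|$ is larger by a factor $A^{\gamma\ell/2}$ at a site within distance $\ell$. There $\psi^2>Q_t(\psi)$, so that site lies in $P_{t-1}$ (in particular $\cE_1=0$). Make $\lfloor\ell/2\rfloor$ such moves, and then follow a cone path for $\lceil\ell\rceil+1$ steps. Lemma~\ref{l:path} gives a regular site on this path, and it satisfies \eqref{e:back}.

\emph{Step 2: many leading sites.} Take $S=S_\ell$. Order $F$ slab by slab, and uniformly at random within each slab. Put $\Theta=A^{\sqrt\ell}$. Call $y\in F$ \emph{leading} if some $\psi\in\cE$ satisfies
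\begin{equation}\label{e:lead}
\psi(y)=1,\qquad\eps\|\psi\|^2+\sum_{x\in F\text{ later than }y}\psi(x)^2\le\Theta^{-1}.
\end{equation}

Choose $\dim\cE_t$ regular sites of $P_{t-1}$ that maximize the modulus of the determinant of the evaluations on $\cE_t$. Let $n_t$ of them lie in $S$, and let $\cE_t'\subset\cE_t$ be the $n_t$-dimensional subspace of functions that vanish at the others. By Cramer's rule and \eqref{e:back},
\[
\sum_{y\in F\cap P_{t-1}}\psi(y)^2\ge A^\ell Q_t(\psi)\qquad\text{on }\cE_t'.
\]
Add the forms $\psi(y)^2$ to $Q_t|_{\cE_t'}$ one at a time, in reverse order. Suppose that the $i$th addition multiplies the determinant by $1+b_i$. Then $b_i$ is the squared dual norm of the $i$th evaluation before the addition, so the site is leading if $b_i>\Theta$. Its squared dual norm after the addition is $b_i/(1+b_i)$. At that moment the squared dual norms of the first $i$ evaluations sum to at most $n_t$. By exchangeability, $b_i/(1+b_i)$ has mean at most $n_t/i$.

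Let $n_t'$ be the number of indices with $b_i>\Theta$. Restrict to the common kernel of those evaluations, which can only decrease the other $b_i$. We obtain
\[
(n_t-n_t')\,\ell\log A\le\sum_{b_i\le\Theta}\log(1+b_i)\le2\log\Theta\sum_i\frac{b_i}{1+b_i}.
\]
Since $\log T=o(\sqrt\ell)$, the mean of $n_t'$ given $S$ is at least $n_t/2$. So the expected number of leading sites is at least $4m$, for an integer $m\ge cq\rho\ell^{-d-2}$ that does not depend on the configuration.

\emph{Step 3: a monotone count.} Now fix the data, the order, and the set $W$ of Lemma~\ref{l:W}. Let $\ind$ denote the number of eigenvalues below $E$, and put
\[
\iota=\ind H-\ind\tH\in[0,|W|].
\]
We allow each free value of the potential to be perturbed by at most $\theta_0=A^{-5r_0}$, and we allow a scalar of modulus at most $\eps$ to be added to the operator. By \eqref{e:G}, $\tH-E$ stays invertible, so $\ind\tH$ is not affected.

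By \eqref{e:G} and \eqref{e:G2}, the sign of $1+\lambda_xG_\sigma(x,x)$ at $\sigma_x=0$ does not depend on the other free sites. If it is positive, raising $V_x$ from $v_x$ to $v_x+\lambda_x$ preserves $\ind\tH$; we then call $v_x$ the \emph{first} value of $x$ and $v_x+\lambda_x$ the \emph{second}. If it is negative, $\ind\tH$ drops by one, and we name the values in the opposite order. In both cases $\ind H$ drops by zero or one. Therefore $\iota$ does not increase when a site moves from near its first value to near its second. It also does not increase under small upward perturbations.

Fix $\theta\in(\theta_0/2,\theta_0)$ and reveal the free sites in order. At each time define $H^-$ by giving every unrevealed site its first value minus $\theta$, and adding the scalar $-\theta\eps$. Define $H^+$ with the second values plus $\theta$ and the scalar $\theta\eps$. The integer $\iota(H^-)-\iota(H^+)$ lies in $[0,|W|]$ and does not increase in time. Call a step a \emph{trial} if at least one of the two values of the current site makes it decrease. Being a trial is determined by the past. Hence, if $|W|\le p_0m/2$, as \eqref{e:X} guarantees, then
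\begin{equation}\label{e:trials}
\p(\text{there are at least $m$ trials})\le\p\big(\mathrm{Bin}(m,p_0)\le|W|\big)\le e^{-p_0m/8}.
\end{equation}

\emph{Step 4: leading sites are trials for most $\theta$.} Let $y$ and $\psi$ satisfy \eqref{e:lead}, and consider $H^\pm$ just after $y$ is revealed. Let $\Pi$ be $\eps$ plus the indicator of the later free sites, so that $\partial_\theta H^\pm=\pm\Pi$. The vector $w=(H^\pm-E)\psi$ satisfies $\langle w,\Pi^{-1}w\rangle\le6A^2/\Theta$. For $g=(H^\pm-E)^{-1}\delta_y$ we have $\langle g,w\rangle=1$. Therefore
\[
|\partial_\theta g(y)|=\langle g,\Pi g\rangle\ge\Theta/6A^2 .
\]
As a function of $\theta$, $g(y)$ is monotone between at most $T^d$ poles. So for at least half of the values of $\theta$ we have $|g(y)|>2/\theta_0$ for both signs. In that case $\ind H^-$ and $\ind H^+$ both drop when $V_y$ increases through the $\theta$-neighbourhood of its actual value. If the actual value is the first, then the second would lower $\iota(H^-)$. If it is the second, then the first would raise $\iota(H^+)$. So the step is a trial.

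Finally, choose the cut and $\theta$ uniformly at random. For a configuration as in Step 1, Steps 2 and 4 show that there are at least $m$ trials with probability at least $T^{-d-1}$ over the auxiliary choices. Together with \eqref{e:trials}, this bounds the probability in the statement by $2e^{-n}+T^{d+1}e^{-p_0m/8}$.
\end{proof}

\subsection{A finite-volume criterion}\label{ss:crit}

\begin{proposition}\label{p:crit}
There is $r_*=r_{i_*}$, depending only on $d,\alpha,\gamma,\lambda_0,p_0,r_0$, with the following property. If
\begin{equation}\label{e:crit}
\p\big(0\text{ is not $(r,2\gamma,\tau)$-good}\big)\le r^{-\kappa}\qquad\text{for }r_0\le r\le r_*,
\end{equation}
then \eqref{e:P} holds for all $i$. If \eqref{e:crit} holds for all $E$ in an open interval, then this is an interval of localization.
\end{proposition}

\begin{proof}
For $i\le i_*$, \eqref{e:P} follows from \eqref{e:crit}, since a flip changes probabilities by a factor at most $1/p_0$.

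Let $i\ge i_*$, and put $\ell=r_i$, $r=r_{i+1}$, $\rho=r^\tau/2$. Outside probability $e^{-2f_{i+1}}$, the set $B_i\cap\Lambda_r(0)$ is covered by $J_i$ boxes of radius $2\ell$. By Proposition~\ref{p:wegner} with $q=1$, outside probability $\exp(-\rho^{1-\alpha/2})$ we have
\begin{equation}\label{e:nonres}
\|(H-E)u\|\ge A^{-\rho}\|u\|\qquad\text{for all $u$ supported in }\Lambda_r(0).
\end{equation}
If $i_*$ is large, the two probabilities sum to at most $e^{-f_{i+1}}$. We show that the two properties make $0$ an $(i+1)$-good site.

Given $u$, put $f=\max_{\Lambda_r(0)}|(H-E)u|$ and $U(t)=\max_{\Lambda_t(0)}|u|$. Let $t\in[4\ell,r-\ell]$ be such that no $y\in B_i\cap\Lambda_r(0)$ has $\big||y|-t\big|\le4\ell$. We claim that
\[
U(t)\le A^{-\gamma_i\ell}U(t+\ell)+Cr^dA^{\rho+\ell^\tau}f .
\]
This is clear if $U(t)$ is attained at an $i$-good site. Otherwise it is attained in $\Lambda_{t-4\ell}(0)$. Apply \eqref{e:nonres} to $u1_{\Lambda_{t-2\ell}(0)}$ and bound the boundary terms by \eqref{e:good}. This gives $U(t)\le Cr^dA^\rho(A^{\ell^\tau}f+A^{-\gamma\ell}U(t))$, and the last term can be absorbed.

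The claim applies to all but $13J_i+6$ multiples $t$ of $\ell$ in $[0,r]$. Iterating it proves goodness.

For the last assertion let $r_{i+1}\le r<r_{i+2}$. If $\Lambda_r(0)\cap B_i=\emptyset$, then $0$ is $(r,\gamma/2,\tau)$-good.
\end{proof}

\section{Smoothness}\label{s:smooth}

\subsection{Choice of parameters}

Let $I$ be an interval of localization. Choose $\gamma$ and $\alpha$ small and then $r_0\ge A$ large, so that \eqref{e:crit} holds for all $E\in I$. From now on constants may depend on all these choices, but not on $E\in I$ or on the large parameter $D$. Put
\[
\eps=A^{-D},\quad T=\lceil D^4\rceil,\quad\beta=\chi/4,\quad q=\lceil D^{2\beta}\rceil,\quad N=\lceil D^{1+\chi-3\alpha}\rceil .
\]
Let $r_j$ be the largest scale not exceeding $D^{1-\beta}$, and let $\ell=r_{j_1}$ be the largest not exceeding $D^\alpha$. Then $\eta=\eps^{o(1)}$, and $\eta$ is smaller than every power of $1/D$.

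By \eqref{e:P} and the covering bound, outside probability $e^{-cD^{1+\alpha}}$,
\begin{equation}\label{e:typ}
B_i\text{ is covered by $\lceil D^{1+\alpha}r_i^{-\zeta}\rceil$ boxes of radius $2r_i$, for all }j_1\le i\le j .
\end{equation}
Apply Proposition~\ref{p:wegner} with $\rho=r_j^{1-\alpha}/2$. Outside an event of the same probability, the set of Lemma~\ref{l:W} has $|W|\le q$. Call the data \emph{typical} if both properties hold.

\subsection{Greedy exploration}\label{ss:greedy}

Suppose that the points of $S$ are more than $L$ apart. Fix the data, a set $W$ to which Lemma~\ref{l:green} applies, and $f\in\C^W$. Put $u_\sigma=G_\sigma f$.

We reveal the free sites one at a time. Let $u^0$ be $u_\sigma$ computed with $\sigma=0$ at the unrevealed sites, and let $a$ be the maximum of $|u^0|$ over those sites. The next site revealed is one where the maximum is attained, and $a$ is its \emph{level}. By the resolvent identity and \eqref{e:G}, for every unrevealed $x$, every $y\in\Lambda_{L/2}(x)$ and every completion $\sigma$,
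\begin{equation}\label{e:greedy}
\big|u_\sigma(y)-u^0(y)+\lambda_x\sigma_xG_\sigma(y,x)u^0(x)\big|\le\vartheta_La,
\end{equation}
where $\vartheta_L=A\sum_{|w|\ge L/2}A^{-\sqrt{|w|}}+AT^d\eta$. Suppose that $\vartheta_L\le A^{-r_0}/2$. Then, by \eqref{e:G2}, a site $x$ revealed at level $a$ satisfies
\begin{equation}\label{e:level}
\tfrac12A^{-r_0}a\le|u_\sigma(x)|\le2A^{r_0}a
\end{equation}
in the final configuration.

\subsection{Sites of a prescribed amplitude}\label{ss:gentle}

Put
\[
b=r_0^{48d},\qquad L=b^5,\qquad k=L^{d+1},\qquad n=k^3,\qquad C_1=2A^{r_0}e^{2b^2}.
\]
These constants satisfy $10n\le r_{i_0}$.

\begin{proposition}\label{p:gentle}
Fix $\delta\in(0,1)$ and let $D$ be large. Let $W$ be a deterministic set with $1\le|W|\le q$, let $\varphi\in\C^W$ be a unit vector, and let $s\in[\eps^{-1/2},\eps^{-3/2}]$. Outside probability $2e^{-N}$ the following holds. If \eqref{e:typ} holds and
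\begin{equation}\label{e:adm}
W\subset B_j,\qquad\|G\|\le\eta^{-3},\qquad\|K\varphi\|\le\eps^{1/20},
\end{equation}
then $u=\sqrt s\,G\varphi$ satisfies $\delta\le|u|\le C_1\delta$ at $N$ regular sites that are mutually more than $\ell$ apart.
\end{proposition}

\begin{proof}
By \eqref{e:PZ}, outside probability $e^{-N}$ the set $Z_{j_1}$ is covered by $N$ boxes of radius $100\ell$. Assume this, together with \eqref{e:typ} and \eqref{e:adm}.

\emph{Step 1: the region where $u$ is large has a large boundary.} By \eqref{e:K}, $\max|u|\ge\sqrt{s/4q}$ and $\|(H-E)u\|\le\sqrt s\,\eps^{1/20}$. So, starting from a maximum of $|u|$, the cone property can be applied $D/30$ times in any directions, and $|u|>\delta$ at all sites reached. Let $\nu$ be the probability measure on these sites given by Lemma~\ref{l:tree}.

Consider the sites within Euclidean distance $n$ of $\{|u|>\delta\}$, and let $\mathcal A$ be the connected component that carries $\nu$. By \eqref{e:good}, $\{|u|>\delta\}\subset\Lambda_{CD}(B_j)$. By \eqref{e:typ}, $\mathcal A$ then has diameter $O(D^3)$, so we may regard it as a subset of $\Z^d$. Let $\Gamma$ be the set of sites adjacent to $\mathcal A$ in the infinite component of its complement. For a finite connected $\mathcal A\subset\Z^d$, this set is connected by steps of sup norm one, by a theorem of Deuschel and Pisztora (see \cite{T}).

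Shoot a ray from a $\nu$-random point in a uniformly random direction. It passes within distance one of $\Gamma$. For $r\ge1$, it passes within distance $2r$ of a given $z$ with probability at most
\[
\int\min\big(1,Cr^2|x-z|^{-2}\big)\,d\nu(x)\le C(r/D)^{1+\chi}.
\]
So the radii $\varrho_i\ge1$ of any boxes covering $\Gamma$ satisfy $\sum\varrho_i^{1+\chi}\ge cD^{1+\chi}$. For our cover of $X_{j_1}$, together with any $2N$ boxes of radius $10\ell$, this sum is at most
\[
CN\ell^2+CD^{1+\alpha}r_j^{\chi+5\alpha}\le CD^{1+\chi-\alpha}+CD^{1+\chi+6\alpha-\beta\chi}=o(D^{1+\chi}).
\]
Hence $\Gamma\setminus X_{j_1}$ contains $2N$ points mutually more than $10\ell$ apart. We call them \emph{roots}. Lemma~\ref{l:path} attaches $n_1=2^{j_1-i_0}\ge(\log D)^2$ leaves to each root.

\emph{Step 2: failure produces many steep places.} Suppose that the conclusion fails. Then there are $N$ roots such that $|u|$ takes no value in $[\delta,C_1\delta]$ within distance $r_{i_0}$ of their leaves.

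Let $z$ be such a leaf, and let $x_0$ be a Euclidean nearest site with $|u(x_0)|>\delta$. Its distance from $z$ lies in $(n,n+1]$. Let $\mathcal B$ be the open Euclidean ball about $z$ with $x_0$ on its boundary, and let $\omega$ be the inner unit normal at $x_0$. Then $|u|\le\delta$ on $\mathcal B$.

Call $x\in\Lambda_{2k}(x_0)$ a \emph{test site} if $\omega\cdot(x-x_0)\ge0$. Since $n=k^3$, every test site satisfies
\begin{equation}\label{e:Y}
Y_x:=\{y\in\Lambda_b(x):\ \omega\cdot(y-x)>1/b\}\subset\mathcal B .
\end{equation}
Let $e$ be a unit lattice vector that maximizes $\omega\cdot e$. The first $k$ sites of an $e$-path from $x_0$ are test sites. Since $C_1>A$, the path cannot jump over $[\delta,C_1\delta]$, so $|u|>C_1\delta$ at all of them.

Partition the torus, once and for all, into at most $(3L)^d$ classes whose points are more than $L$ apart. Within some class, $|u|>C_1\delta$ at no fewer than $m=Nn_1L/3^d$ test sites.

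\emph{Step 3: steep places are improbable.} Fix in advance the $N$ roots, their leaves, the points $x_0$ and the class. There are at most $(3L)^d(T^dr_0^{Cn_1})^N$ choices, with $C=C(d,\alpha)$. Let $S$ be the set of test sites in the class, and condition on the data of $S$. On the event in question all test sites are regular, so $F=S$, and Lemma~\ref{l:green} applies. Run the greedy exploration with $f=\sqrt s\,\varphi$.

Let $x$ be revealed at a level $a\ge e^{2b^2}\delta$. We claim that at most one value of $\sigma_x$ has a completion with $|u|\le\delta$ on $Y_x$. Suppose that $\sigma$ and $\sigma'$ are two such completions, with $\sigma_x=0$ and $\sigma_x'=1$. By \eqref{e:level}, $|u_{\sigma'}(x)|>A\delta$. So Lemma~\ref{l:leak} gives $y\in Y_x$ with $|G_{\sigma'}(y,x)|\ge e^{-b^2}$. Then \eqref{e:greedy} yields
\[
2\delta\ge|u_\sigma(y)-u_{\sigma'}(y)|\ge(\lambda_0e^{-b^2}-2\vartheta_L)a>2\delta,
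\]
a contradiction.

By \eqref{e:level}, every site with $|u|>C_1\delta$ is revealed at such a level. So our event has probability at most $(1-p_0)^m$. Since $L\gg\log r_0$ and $n_1\gg\log T$, the sum over all choices is at most $e^{-N}$.
\end{proof}

\subsection{The oscillatory estimate}\label{ss:osc}

Now take $S=S_h$ with $h=(\log D)^4$, and let $W$ be given by Lemma~\ref{l:W}. For $|z-E|\le\eps^{3/4}$ put
\[
G(z)=(\tH-z)^{-1},\qquad K(z)=1-G(z)_{WW},\qquad w(z)=G(z)\delta_0|_W .
\]
Their norms and the norms of their derivatives are at most $\eps^{-o(1)}$. Let $\mathbb D$ be the disc $|z-E-i\eps|\le\eps/2$. For $z\in\mathbb D$ we have $\operatorname{Im}K(z)\le-c\eps$ and
\begin{equation}\label{e:wood}
\langle\delta_0,(H-z)^{-1}\delta_0\rangle=G(z)(0,0)+w^{\mathsf T}K(z)^{-1}w .
\end{equation}
Put $s_0=\eps^{-1/2}$, $t=\eps^{-1/8}$ and $B_s=-isK(z)-tK(z)^2$. Then
\begin{equation}\label{e:split}
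K(z)^{-1}=\big(is_0+tK(z)\big)\int_0^1e^{\theta B_{s_0}}\,d\theta+i\int_{s_0}^\infty e^{B_s}\,ds .
\end{equation}

\begin{proposition}\label{p:osc}
For $z\in\mathbb D$ and $s\in[\eps^{-1/2},\eps^{-3/2}]$,
\[
\big|\E\big[1_{\mathrm{typical}}\,w^{\mathsf T}e^{B_s}w\big]\big|\le\exp(-D^{1+\chi/2}).
\]
\end{proposition}

\begin{proof}
By Lemma~\ref{l:sphere}, $w^{\mathsf T}e^{B_s}w$ is the average over unit vectors $\varphi\in\C^W$ of
\[
\mathcal I=(w^{\mathsf T}\varphi)(\varphi^*w)\,P(B_s,\varphi^*B_s\varphi)\,e^{\varphi^*B_s\varphi}.
\]
The factor in front of the exponential has modulus at most $e^{CqD}$, and
\begin{equation}\label{e:Re}
\operatorname{Re}\varphi^*B_s\varphi\le-t\|K(E)\varphi\|^2+o(1).
\end{equation}
There are at most $e^{CqD}$ possible sets $W$, and $qD=O(D^{1+\chi/2})$. Fix a deterministic $W$ and a vector $\varphi$. It suffices to bound by $\exp(-D^{1+3\chi/4})$ the expectation of $\mathcal I$ on the event that the data are typical and produce this $W$.

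Run the greedy exploration at the real energy $E$ with $f=\sqrt s\,\varphi$. Stop as soon as $|u^0|\le A^{-r_0}$ on the set $F'$ of unrevealed sites. Put $\delta=A^{-2r_0}/3C_1$ and $N_1=N/2(3h)^d$. Call the outcome \emph{rich} if $|u^0|\ge A^{-r_0}\delta/2$ at no fewer than $N_1$ sites of $F'$.

\emph{Outcomes that are not rich.} A regular site of $S$ with $\delta\le|u|\le C_1\delta$ is free, and by \eqref{e:level} it lies in $F'$. By \eqref{e:greedy} it satisfies $|u^0|\ge A^{-r_0}\delta/2$. The $N$ sites of Proposition~\ref{p:gentle} can be chosen independently of the labels. So, outside probability $e^{-cN_1}$, at least $N_1$ of them lie in $S$.

Therefore the event that the outcome is not rich and $\|K(E)\varphi\|\le\eps^{1/20}$ has probability at most $3e^{-cN_1}$. If $\|K(E)\varphi\|>\eps^{1/20}$, then \eqref{e:Re} gives a factor $\exp(-\eps^{-1/40})$. Hence these outcomes contribute at most $e^{CqD-cN_1}$.

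\emph{Rich outcomes.} Condition on the exploration. Let $G^0(z)$ correspond to $\sigma=0$ on $F'$. Let $O$ be the off-diagonal part of $G^0(z)_{F'F'}$, and put $t_x(z)=\lambda_x/(1+\lambda_xG^0(z)(x,x))$. Define
\[
G_\xi(z)=G^0(z)-G^0(z)\,\Xi(1+O\Xi)^{-1}G^0(z),\qquad\Xi=\operatorname{diag}(\xi_xt_x(z))_{x\in F'} .
\]
For $\xi=\sigma\in\{0,1\}^{F'}$ this is the Green function of the completion $\sigma$, by the resolvent identity. By \eqref{e:G}, $\|O\|$ is smaller than every power of $1/D$. So the formula extends $\mathcal I$ holomorphically to the polydisc $|\xi_x|\le4T^d$.

On $F'$ the functions $\sqrt s\,G^0(z)\varphi$ and $\sqrt s\,G^0(z)\bar\varphi$ differ from $u^0$ and $\overline{u^0}$ by $O(\eps^{1/5})$. In particular they are bounded. Hence $K_\xi\varphi$ and $K_\xi\bar\varphi$ vary by at most $s^{-1/2}\eps^{-o(1)}$ on the polydisc, and $t\varphi^*K_\xi^2\varphi$ varies by $o(1)$. It follows that, uniformly on the polydisc,
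\[
\varphi^*B_s(\xi)\varphi=\varphi^*B_s(0)\varphi-i\sum_{x\in F'}a_x\xi_x+o(1),\qquad a_x=t_x(E)|u^0(x)|^2 .
\]
The $a_x$ are real. By \eqref{e:G2} they satisfy $|a_x|\le1$, and $|a_x|\ge c$ for at least $N_1$ sites.

Thus $\mathcal I=\Psi(\xi)e^{-i\sum a_x\xi_x}$, where $\Psi$ is holomorphic and $|\Psi|\le e^{CqD}$. Each $\mu_x=|\E e^{-ia_x\sigma_x}|$ is at least $1/2$. Expand $\Psi$ in monomials $\xi^{\mathbf m}$ and use Cauchy's estimates:
\[
|\E\,\mathcal I|\le e^{CqD}\sum_{\mathbf m}\Big(\frac2{4T^d}\Big)^{\sum_x\mathbf m_x}\prod_{x\in F'}\mu_x\le2e^{CqD-cN_1}.
\]
Since $N_1\ge D^{1+\chi-4\alpha}$, both contributions are small enough.
\end{proof}

\subsection{Proof of Theorem~\ref{t:main} and Corollary~\ref{c:wegner}}

Let $m(z)=\int(x-z)^{-1}d\cN(x)$, and let $m_T(z)$ be the expectation of \eqref{e:wood}. We first compare them for $z\in\mathbb D$.

Under \eqref{e:typ}, some sphere $|x|=r$ with $r\in[T/10,T/5]$ is at distance at least $D^2$ from $B_j$. Iterating \eqref{e:good} shows that $(H-z)^{-1}\delta_0$ is $O(e^{-cD^2})$ near this sphere. Cut it off there. We see that \eqref{e:wood} differs by $O(e^{-cD^2})$ from the same quantity for any operator, on $\Z^d$ or on a larger torus, whose potential agrees with ours on $\Lambda_{T/3}(0)$. Hence
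\begin{equation}\label{e:vol}
|m-m_T|+|m_L-m_T|\le e^{-cD^{1+\alpha}}\qquad\text{on $\mathbb D$, for every torus of side }L\ge T .
\end{equation}

Insert \eqref{e:split} into \eqref{e:wood}. Let $g(z)$ be the expectation, over typical data, of $G(z)(0,0)$ plus the term that comes from the first summand in \eqref{e:split}. For $|z-E|\le\eps^{3/4}$ the Hermitian part of $B_{s_0}$ is at most $o(1)$. So $g$ is holomorphic on that disc, and $|g|\le\eps^{-1}$ there.

For $z\in\mathbb D$ we have $\|e^{B_s}\|\le2e^{-c\eps s}$, so the range $s\ge\eps^{-3/2}$ is negligible. Atypical data contribute at most $2\eps^{-1}e^{-cD^{1+\alpha}}$. Proposition~\ref{p:osc} and \eqref{e:vol} now give
\[
|m-g|\le e^{-cD^{1+\alpha}}\quad\text{on }\mathbb D .
\]
This is smaller than every power of $\eps$. Apply Cauchy's estimates to $g$ on the larger disc and to $m-g$ on $\mathbb D$. For every $l$ we get
\[
|m^{(l)}(E+i\eps)|\le C_l\,\eps^{-1-3l/4},\qquad E\in I,\quad0<\eps\le1 .
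\]
Given $l'$, take $l>4l'+4$ and integrate $l-l'$ times in $\eps$. This shows that $m^{(l')}$ is bounded on $I+i(0,1]$. Hence $m$ extends smoothly to $I$, and $d\cN$ has the smooth density $\pi^{-1}\operatorname{Im}m(E+i0)$ on $I$. This proves Theorem~\ref{t:main}.

By translation invariance, the expectation in Corollary~\ref{c:wegner} is at most $2\eps L^d\operatorname{Im}m_L(E+i\eps)$. For small $\eps$ and $L\ge T$, this is at most $C\eps L^d$ by \eqref{e:vol}. For $\eps$ bounded below the claim is trivial.\qed

\section{Large disorder and spectral edges}\label{s:examples}

\begin{proof}[Proof of Theorem~\ref{t:large}]
We may assume that $|\omega_0|\le1$ and $M=g$. Take $\lambda_0=1$, $p_0=1/4$, $\gamma=1/8$ and $\alpha=\chi^2/400$. Then $\kappa,r_0,r_*$ in Proposition~\ref{p:crit} depend only on $d$. Put $p_d=\frac12(3r_*)^{-d}r_*^{-\kappa}$.

For large $g$ we have $\p(|V_0-E|<\sqrt g)\le2p_d$ for all $E$. In particular our choice of $\lambda_0$ and $p_0$ is legitimate. If $|V_y-E|\ge\sqrt g$, then
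\[
|u(y)|\le A^{-1/3}\max_{\Lambda_1(y)}|u|+|(H-E)u(y)| .
\]
If this holds throughout $\Lambda_r(0)$, then $0$ is $(r,1/4,\tau)$-good. So \eqref{e:crit} holds at all energies. Now apply Proposition~\ref{p:crit} and Theorem~\ref{t:main}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:edge}]
By symmetry it suffices to treat the top edge $E_+=2d+v_+$, where $v_+$ is the maximum of the support of $V_0$. Kill the simple random walk at $x$ with probability $1-2d/(2d+v_+-V_x)$. Let $\pi_r$ be the probability that the walk from $0$ leaves $\Lambda_{r-1}(0)$ alive. Then
\[
|u(0)|\le\pi_r\max_{\Lambda_r(0)}|u|+Cr^2\max_{\Lambda_r(0)}|(H-E_+)u| .
\]
Such a walk visits at least $\lfloor r\rfloor$ distinct sites, so $\E\pi_r\le A^{-4\gamma r}$ for some $\gamma>0$. Hence $\pi_r\le A^{-3\gamma r}$ outside probability $A^{-\gamma r}$. Take $r_0$ large. Then \eqref{e:crit} holds for all $E$ in a neighbourhood of $E_+$ that depends on $r_*$, and Proposition~\ref{p:crit} applies.
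\end{proof}

\appendix
\section{Technical lemmata}\label{app}

The first lemma says that cone paths fill a set of dimension greater than one. It is the essential use of $d\ge3$.

\begin{lemma}\label{l:tree}
There is an absolute $\chi\in(0,1)$ with the following property. Let $L$ be large. Suppose that, starting from a given site, the cone property can be applied $L$ times in succession in any directions. Then the sites so reached carry a probability measure $\nu$ with $\nu(\Lambda_r(z))\le C(r/L)^{1+\chi}$ for all $z$ and all $r\ge1$.
\end{lemma}

\begin{proof}
We use $\ell^1$ distances and write $\|v\|_\perp=\sum_{i\ge2}|v_i|$. Let $P$ be an $e_1$-path that advances the first coordinate by at least $r$ in at most $r$ steps. Any two of its points satisfy $\|y-y'\|_\perp\le|y_1-y_1'|$.

From a point $y\in P$, run paths in the directions $e_2$, $-e_2$ and $e_3$, each until it has advanced by $w$ or $w+1$. We claim that one of the three endpoints is more than $w/20$ from $P$. Suppose not, and let $v$ be one of the displacements. Let $w'$ be its advance, and let $o$ be the sum of the moduli of its coordinates other than the first and the advancing one. The cone gives $|v_1|+o\le w'$. Closeness to $P$ gives $w'+o\le|v_1|+w/20$. So $o\le w/40$ and $19w/20\le|v_1|\le w+1$. Two of the displacements, $v$ and $v'$, have first coordinates of the same sign. Then $\|v-v'\|_\perp\ge39w/20$, whereas closeness to $P$ gives $\|v-v'\|_\perp\le3w/20+1$. This proves the claim.

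Put $k=80000$, let $\varrho\ge20$ be an integer, and let $r=100^{k+2}\varrho$. For each $w=100^i\varrho$ with $2\le i\le k+1$, choose $r/20w$ points of $P$ whose first coordinates are at least $10w$ apart. From each of them run a branch given by the claim. It stays within $4w$ of its starting point. It contains $w/100\varrho$ points whose distances to $P$ lie in $(w/40,w/20]$ and differ pairwise by at least $\varrho$. In total we obtain $kr/2000\varrho$ points, mutually at least $\varrho$ apart, and each is reached in at most $2r$ steps.

With $Q=20\cdot100^{k+2}$, these are $2Q$ points at mutual distance at least $20r/Q$. Start with $r$ a power of $Q$ in $(L/3Q,L/3]$. Repeat the construction from each new point with $r/Q$ in place of $r$, down to $r=Q$. All descendants of a new point stay within $6r/Q$ of it. So the uniform measure on the last generation has the required property, with $1+\chi=\log(2Q)/\log Q$.
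\end{proof}

The next lemma shows that a flip on the boundary of a region where a solution is small must be felt inside that region. We use the notation of Section~\ref{ss:gentle}.

\begin{lemma}\label{l:leak}
Let $x$ be a free site, let $G$ satisfy \eqref{e:G}, and define $Y_x$ by \eqref{e:Y} for a Euclidean unit vector $\omega$. Suppose that some $u$ solves $(H-E)u=0$ on $\Lambda_1(x)$, and that $|u|\le\delta$ on $Y_x$ and $|u(x)|>A\delta$. Then $\max_{y\in Y_x}|G(y,x)|\ge e^{-b^2}$.
\end{lemma}

\begin{proof}
Assume that $x=0$ and $\omega_1\ge\dots\ge\omega_d\ge0$. The cone property in the direction $e_1$ forces $\omega_1-\omega_2\le1/b$. Suppose that the conclusion fails. Put
\[
v=G(\cdot,0)1_{\Lambda_{b-1}(0)},\qquad t=\sqrt b/4,\qquad f(y)=e^{t\omega\cdot y}v(y).
\]
The function $(H-E)v-\delta_0$ consists of boundary terms. Those coming from $Y_0$ are at most $e^{-b^2}$. The others are $O(e^{-\sqrt b})$ and lie where $\omega\cdot y\le2$. Hence $\|e^{t\omega\cdot y}(H-E)v\|\le2$.

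Up to an operator of norm at most $A$, the conjugate $e^{t\omega\cdot y}(H-E)e^{-t\omega\cdot y}$ is the Fourier multiplier $p(\theta)=\sum_le^{t\omega_l}e^{i\theta_l}$. The set $\{|p|\le se^{t\omega_1}\}$ has measure $O(s)$, and $|\hat f|^2\le(2b)^d\|f\|^2$. So $\|p\hat f\|\ge cb^{-d}e^{t\omega_1}\|f\|$. Since $\omega_1\ge d^{-1/2}$, we get $\|f\|\le Cb^de^{-t\omega_1}$. Therefore
\begin{equation}\label{e:carl}
|v(y)|\le1/b\qquad\text{whenever }\omega\cdot y\ge-\omega_1+b^{-1/3}.
\end{equation}

Put $a=r_0^4$, so that $b=a^{12d}$. By pigeonhole there is $\varrho\in\{b^{-1/3}a^{2i}:0\le i\le d\}$ such that no $\omega_1-\omega_l$ lies in $(\varrho,a^2\varrho]$. The set $J=\{l:\omega_1-\omega_l\le\varrho\}$ contains $1$ and $2$.

Let $\mathcal L$ be the set of $y\in\Lambda_a(0)$ with $y_l=0$ for $l\notin J$ and $\sum_ly_l=0$. On $\mathcal L$ we have $|\omega\cdot y|\le da\varrho$. By \eqref{e:carl}, the equation at $y\in\mathcal L$ reads
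\[
\sum_{l\in J}v(y-e_l)=\delta_0(y)+O(A/b).
\]
Choose unimodular numbers $z_l$, $l\in J$, with sum zero. Multiply by $\prod_{l\in J}z_l^{y_l}$ and sum over $\mathcal L$. On the left everything cancels, except for boundary terms of total size $O(a^de^{-\sqrt a})$. The right side is $1+O(Aa^d/b)$. This is a contradiction.
\end{proof}

The last identity is of the kind found by Nelson \cite{N} for the Weyl calculus of matrices.

\begin{lemma}\label{l:sphere}
For a complex $q\times q$ matrix $B$, put $P(B,x)=\frac1{(q-1)!}(1+\partial_x)^q\det(x-B)$. Then $|P(B,x)|\le(q+2\|B\|)^q$ for $|x|\le\|B\|$, and
\[
e^B=\int\varphi\varphi^*\,P(B,\varphi^*B\varphi)\,e^{\varphi^*B\varphi}\,d\varphi ,
\]
where $d\varphi$ is the uniform probability measure on the unit sphere of $\C^q$.
\end{lemma}

\begin{proof}
The bound follows by expanding the derivatives. Both sides of the identity are entire in $B$ and unitarily covariant. So we may take $B=\operatorname{diag}(\mu_1,\dots,\mu_q)$ with real $\mu_i$. The off-diagonal entries then vanish by symmetry.

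The vector $(|\varphi_i|^2)_i$ is uniformly distributed on the simplex. For an entire function $f$, the Hermite--Genocchi formula for divided differences gives $\int f^{(q-1)}(\varphi^*B\varphi)\,d\varphi=(q-1)!\,f[\mu_1,\dots,\mu_q]$. Differentiating in $\mu_i$, we get
\[
\int|\varphi_i|^2f^{(q)}(\varphi^*B\varphi)\,d\varphi=(q-1)!\,f[\mu_1,\dots,\mu_q,\mu_i].
\]
For $f(x)=e^x\det(x-B)$ the last divided difference equals $e^{\mu_i}$.
\end{proof}

\begin{thebibliography}{AGKW}

\bibitem[AGKW]{AGKW} M. Aizenman, F. Germinet, A. Klein, S. Warzel, On Bernoulli decompositions for random variables, concentration bounds, and spectral localization, {\it Probab. Theory Related Fields} {\bf 143} (2009).

\bibitem[B]{B} J. Bourgain, An application of group expansion to the Anderson--Bernoulli model, {\it Geom. Funct. Anal.} {\bf 24} (2014).

\bibitem[BK]{BK} J. Bourgain, C. Kenig, On localization in the continuous Anderson--Bernoulli model in higher dimension, {\it Invent. Math.} {\bf 161} (2005).

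\bibitem[BCKP]{BCKP} A. Bovier, M. Campanino, A. Klein, J. F. Perez, Smoothness of the density of states in the Anderson model at high disorder, {\it Comm. Math. Phys.} {\bf 114} (1988).

\bibitem[CKM]{CKM} R. Carmona, A. Klein, F. Martinelli, Anderson localization for Bernoulli and other singular potentials, {\it Comm. Math. Phys.} {\bf 108} (1987).

\bibitem[Ch]{Ch} V. Chulaevsky, Universality of smoothness of density of states in arbitrary higher-dimensional disorder under non-local interactions I, preprint (2016).

\bibitem[CS]{CS} W. Craig, B. Simon, Log H\"older continuity of the integrated density of states for stochastic Jacobi matrices, {\it Comm. Math. Phys.} {\bf 90} (1983).

\bibitem[DS]{DS} J. Ding, C. Smart, Localization near the edge for the Anderson Bernoulli model on the two dimensional lattice, {\it Invent. Math.} {\bf 219} (2020).

\bibitem[DKM]{DKM} D. R. Dolai, M. Krishna, A. Mallick, Regularity of the density of states of random Schr\"odinger operators, arXiv:1904.11854.

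\bibitem[DK]{DK} H. von Dreifus, A. Klein, A new proof of localization in the Anderson tight binding model, {\it Comm. Math. Phys.} {\bf 124} (1989).

\bibitem[FS]{FS} J. Fr\"ohlich, T. Spencer, Absence of diffusion in the Anderson tight binding model for large disorder or low energy, {\it Comm. Math. Phys.} {\bf 88} (1983).

\bibitem[GKM]{GKM} A. Gorodetski, V. Kleptsyn, G. Monakov, H\"older regularity of stationary measures, arXiv:2209.12342.

\bibitem[I]{I} J. Imbrie, Localization and eigenvalue statistics for the lattice Anderson model with discrete disorder, {\it Rev. Math. Phys.} {\bf 33} (2021).

\bibitem[L]{L} \'E. Le Page, R\'epartition d'\'etat d'un op\'erateur de Schr\"odinger al\'eatoire, in {\it Probability Measures on Groups VII}, Lecture Notes in Math. {\bf 1064}, Springer, 1984.

\bibitem[LLZ]{LLZ} L. Li, S. Liu, L. Zhang, Localization near the edge for the lattice Anderson--Bernoulli model in general dimension, arXiv:2609.30209.

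\bibitem[LZ]{LZ} L. Li, L. Zhang, Anderson--Bernoulli localization on the three-dimensional lattice and discrete unique continuation principle, {\it Duke Math. J.} {\bf 171} (2022).

\bibitem[MM]{MM} F. Martinelli, L. Micheli, On the large-coupling-constant behavior of the Liapunov exponent in a binary alloy, {\it J. Stat. Phys.} {\bf 48} (1987).

\bibitem[Mo]{Mo} G. Monakov, Log-H\"older regularity of stationary measures, arXiv preprint (2024).

\bibitem[N]{N} E. Nelson, Operants: a functional calculus for non-commuting operators, in {\it Functional Analysis and Related Fields}, Springer, 1970.

\bibitem[ST]{ST} B. Simon, M. Taylor, Harmonic analysis on $\mathrm{SL}(2,\R)$ and smoothness of the density of states in the one-dimensional Anderson model, {\it Comm. Math. Phys.} {\bf 101} (1985).

\bibitem[T]{T} \'A. Tim\'ar, Boundary-connectivity via graph theory, arXiv:0711.1713.

\bibitem[W]{W} F. Wegner, Bounds on the density of states in disordered systems, {\it Z. Phys. B} {\bf 44} (1981).

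\end{thebibliography}
\end{document}
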